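# Superrigidity of infinite $q$-Gaussian factors and classification of $q$-Gaussian crossed products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Junge, Longfield and Udrea proved that isomorphic generalized $q$-Gaussian algebras come from stably orbit equivalent actions, assuming rigidity of the inclusions and approximation properties of the groups. Let $q\neq0$. For the conjugation representation we replace both assumptions by a centralizer condition, which for finitely generated groups follows from their ICC hypothesis. We also obtain unitary conjugacy of the base algebras, orbit equivalence, and the value of $q$. For the regular representation we give a complete classification, for all groups and all free ergodic actions. The main ingredient is that $\Gamma_q(\ell^2)$ has trivial fundamental group and outer automorphism group $O(\ell^2)$.

## 1. Introduction

### Known results

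To a probability measure preserving (p.m.p.) action $G\curvearrowright A=L^\infty(X)$, Junge, Longfield and Udrea [JLU] attach an algebra $M=A\rtimes\Gamma_q^\pi(G,K)$. Here $\dim K=\infty$, and $\pi$ is the trivial or the conjugation representation on $\ell^2G$. Their main theorem [JLU, Theorem 1.1] concerns two isomorphic such algebras with the same $q$. It assumes that the actions are free and ergodic, both inclusions $A\subset M$ are rigid, the commutator subgroups are ICC, and one of the following holds:

- $q=0$;
- both groups have the Haagerup property;
- $\pi$ is trivial and the commutator subgroups lie in one of three Popa–Vaes classes of weakly amenable groups.

The conclusion is that the base algebras intertwine into each other [JLU, Corollary 6.3], and that the actions are *stably* orbit equivalent. Their Theorem 1.6 is the analogue for $(A\bar\otimes\Gamma_q(\ell^2G\otimes K))\rtimes G$. They leave open whether $M$ remembers $q$, and whether orbit equivalence implies isomorphism.

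Junge and Udrea [JU] later obtained mutual intertwining without rigidity, but only for finite-dimensional multiplicity and under a growth condition on the coefficients. They do not obtain unitary conjugacy.

The factor $\Gamma_q(\ell^2)$ is strongly solid [DP], and for $q\ne0$ it is not a free group factor [Ca]. The strongest classification result I know is due to Ding and Yang [DY]: $\Gamma_q(\ell^2)\cong\Gamma_{q'}(\ell^2)$ implies $q=q'$. Isono [Is] proved stable strong solidity, structural results for Bogoliubov crossed products, and outerness of Bogoliubov automorphisms. These results neither describe all isomorphisms nor determine the fundamental group.

### Setting

A **datum** consists of:

- a number $q$ with $0<|q|<1$;
- a free ergodic p.m.p. action of a countably infinite group $G$ on a standard probability space $X$, with $A=L^\infty(X)$;
- a homomorphism $\chi$ from $G$ to a countable abelian group $D$;
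- an orthogonal representation $\pi$ of $G$ on a separable real Hilbert space $H_\circ$;
- a $\pi$-invariant orthogonal decomposition $(H_\circ)_{\mathbb C}=\bigoplus_{d\in D}H_\circ[d]$ into nonzero subspaces, such that complex conjugation maps $H_\circ[d]$ to $H_\circ[-d]$.

Put $K=\ell^2_{\mathbb R}$, $H=H_\circ\otimes K$ and $\Gamma=\Gamma_q(H)$. The compact group $\hat D$ acts on $\Gamma$. Elements of the spectral subspace $\Gamma[d]$ are called *homogeneous of degree $d$*. Define
$$N=\Gamma[0],\qquad M=\overline{\operatorname{span}}\,\{(A\otimes\Gamma[\chi(g)])u_g:g\in G\}\subset (A\bar\otimes\Gamma)\rtimes G .$$

If $D=0$, then $M$ is the full crossed product. The algebra $A\rtimes\Gamma_q^\pi(G,K)$ of [JLU] is obtained from $D=G/[G,G]$ and $(H_\circ)_{\mathbb C}=\ell^2G$, with $\bar\delta_g=\delta_{g^{-1}}$ and $\deg\delta_g=\chi(g)$ (Lemma 4.2).

Call a datum **separating** if there are homogeneous unit vectors $h_1,\dots,h_l\in (H_\circ)_{\mathbb C}$, with $l\ge1$, and $c<1$ such that
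$$\varphi(g):=\prod_{j}|\langle h_j,\pi_gh_j\rangle|^2\le c\qquad\text{for all }g\in\ker\chi\setminus\{e\}.$$
This places no condition on the action.

### New results

Indices $1,2$ refer to two data, and $\prec$ denotes Popa's intertwining.

**Theorem A.** Let $\theta:M_1\to M_2$ be an isomorphism, and suppose both data are separating. Then:

1. $q_1=q_2$ and $|D_1|=|D_2|$;
2. $\theta(A_1)$ is unitarily conjugate to $A_2$;
3. the two actions are orbit equivalent.

The same holds for arbitrary data if $\theta(A_1)\prec A_2$ and $A_2\prec\theta(A_1)$.

**Corollary B.** Suppose $A_1\rtimes\Gamma_{q_1}^\pi(G_1,K)\cong A_2\rtimes\Gamma_{q_2}^\pi(G_2,K)$, with $q_i\ne0$ and free ergodic actions. Then $q_1=q_2$, $|G_1^{\rm ab}|=|G_2^{\rm ab}|$, the base algebras are unitarily conjugate, and the actions are orbit equivalent, in each of the following cases.

1. $\pi$ is conjugation, and each $G_i$ has a finite subset whose centralizer meets $[G_i,G_i]$ trivially.
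2. The hypotheses of [JLU, Theorem 1.1] hold.

Case 1 needs no rigidity and no approximation property. It covers all finitely generated groups with trivial center or ICC commutator subgroup, and all nontrivial free products.

Case 1 also shows that orbit equivalence does not imply isomorphism. Free ergodic actions of $\mathbb Z$ and of the infinite dihedral group are orbit equivalent [OW], but the abelianizations have different cardinalities. In particular [JLU, Corollary 1.7], whose proof uses left translation rather than conjugation, does not hold for these algebras.

**Theorem C.** Consider two separating data with $D_i=0$. Then $M_1\cong M_2$ if and only if $q_1=q_2$ and there are an orbit equivalence $\Delta:X_1\to X_2$ and a measurable field of orthogonal isomorphisms $U_x:H_1\to H_2$ with
$$U_{gx}(\pi_1(g)\otimes1)=(\pi_2(\omega(g,x))\otimes1)U_x\quad\text{a.e.},$$
where $\Delta(gx)=\omega(g,x)\Delta(x)$.

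In particular, take the left regular representations of arbitrary countably infinite groups. The factors $(A\bar\otimes\Gamma_q(\ell^2_{\mathbb R}G\otimes K))\rtimes G$ are then classified exactly by $q$ and the orbit equivalence class of the action.

**Theorem D.** Let $0<|q|,|q'|<1$ and $H=\ell^2_{\mathbb R}$. If $\Gamma_q(H)\cong\Gamma_{q'}(H)^t$, then $q=q'$ and $t=1$. Every automorphism of $\Gamma_q(H)$ has the form $\operatorname{Ad}u\circ\Gamma_q(U)$ for a unique $U\in O(H)$. Thus the fundamental group is trivial and $\operatorname{Out}\Gamma_q(H)\cong O(H)$.

**Scope.** We do not treat $q=0$, where Theorem D is false [Ra]. Some hypothesis is needed in Theorem A: for trivial $\pi$ and $D$ we have $M=(A\rtimes G)\bar\otimes\Gamma$, and $A\rtimes G$ need not determine the orbit equivalence class [CJ]. Only Corollary B(2) relies on a result of [JLU].

## 2. Fock space estimates

Inner products are linear in the second variable. In this section $H$ is any real Hilbert space. Let $\mathcal F(H)=\bigoplus_n\mathcal F_n(H)=L^2(\Gamma_q(H))$ be the $q$-Fock space, with vacuum $\Omega$ and inner product
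$$\langle h_1\otimes\dots\otimes h_n,k_1\otimes\dots\otimes k_n\rangle=\sum_{\sigma\in S_n}q^{\operatorname{inv}\sigma}\prod_i\langle h_i,k_{\sigma(i)}\rangle .$$
Elementary tensors are called *words*. Let $P_n$ be the projection onto length $n$, and put $\Phi=\sum_n q^nP_n$. Write $\lambda,\rho$ for left and right multiplication, and $\ell,r$ for left and right creation.

We use the following standard facts [BS, BKS, Bo].

**(F1)** In each length, the $q$-inner product is equivalent to the usual one. Concatenation $\mathcal F_i\otimes\mathcal F_j\to\mathcal F_{i+j}$ has norm at most $C^{1/2}$, where $C=\prod_{n\ge1}(1-|q|^n)^{-1}$.

**(F2)** For $h\in H_{\mathbb C}$ we have $s(h)=\ell(h)+\ell(\bar h)^*$ and $\rho(s(h))=r(h)+r(\bar h)^*$. Moreover
$$\ell(h)^*\ell(k)=q\ell(k)\ell(h)^*+\langle h,k\rangle,\quad \ell(h)^*r(k)=r(k)\ell(h)^*+\langle h,k\rangle\Phi,\quad \Phi\ell(h)=q\ell(h)\Phi,$$
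and likewise with $\ell$ and $r$ exchanged.

**(F3)** For a word $v$ there is a unique polynomial $W(v)$ in the $s(h)$ with $W(v)\Omega=v$. The vector $W(v)v'$ is $v\otimes v'$ plus a linear combination of shorter words. These are obtained by deleting pairs consisting of a letter $h$ of $v$ and a letter $k$ of $v'$ with $\langle\bar h,k\rangle\ne0$. The remaining letters keep their order.

**(F4)** A real contraction $T$ induces a trace preserving unital completely positive map $\Gamma_q(T)$, acting as $T^{\otimes n}$ in length $n$. Isometries give embeddings, and projections give conditional expectations. Strong convergence of contractions gives pointwise $\|\cdot\|_2$-convergence. In particular $\Phi=\Gamma_q(q1)$.

Let $w,w'$ be words of length $r$ in a space $L\perp H$. For words $v,v'$ in $H$ we have $\langle w\otimes v',v\otimes w'\rangle=q^{r|v|}\langle w,w'\rangle\langle v',v\rangle$. Therefore
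$$E_{\Gamma_q(H)}\big(W(w)^*aW(w')\big)=\langle w,w'\rangle\,\Phi^r(a),\qquad a\in\Gamma_q(H).\tag{2.1}$$

The next estimate is a small variant of [DY, Lemma 2.1].

**Lemma 2.1.** For orthonormal families $(f_i)_{i\le n}$ and $(f_i')_{i\le n}$ in $H_{\mathbb C}$, both
$$\frac1n\sum_i\lambda(s(f_i)^*)\rho(s(f_i'))-\frac1n\sum_i\langle f_i,f_i'\rangle\Phi\qquad\text{and}\qquad\frac1n\sum_is(f_i)^*s(f_i)-1$$
have norm at most $4C/\sqrt n$.

*Proof.* By (F2),
$$\lambda(s(f)^*)\rho(s(f'))-\langle f,f'\rangle\Phi=\ell(\bar f)r(f')+\ell(\bar f)r(\bar f')^*+r(f')\ell(f)^*+\ell(f)^*r(\bar f')^*.$$
By (F1), a row of creation operators of orthonormal vectors has norm at most $C^{1/2}$. Each of the four sums over $i$, or its adjoint, is such a row times a column of norm at most $(nC)^{1/2}$. The second estimate is proved in the same way. ∎

A long block of new letters makes the two sides of a word almost independent.

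**Lemma 2.2.** There is $r_0=r_0(q)$ such that for all $r\ge r_0$ and all $H,L$, the concatenation map
$$J:\mathcal F(H)\otimes\mathcal F_r(L)\otimes\mathcal F(H)\to\mathcal F(H\oplus L)$$
satisfies $\frac12\|\zeta\|\le\|J\zeta\|\le2\|\zeta\|$.

*Proof.* Write $\mathcal F=\mathcal F(H)$. Let $\mathsf R_i:\mathcal F\to\mathcal F\otimes\mathcal F_i$ and $\mathsf L_i:\mathcal F\to\mathcal F_i\otimes\mathcal F$ be the adjoints of concatenation. They have norm at most $C^{1/2}$. On a word, they sum over all ways of pulling $i$ letters out to the right, respectively left, with a factor $q$ for each crossing.

The inner product $\langle v\otimes w\otimes v',x\otimes w'\otimes x'\rangle$ is a sum over matchings of letters, in which $w$ must be matched with $w'$. Group the matchings by the number $i$ of strands from $v$ to $x'$ and the number $j$ of strands from $v'$ to $x$. These strands cross the middle block $r(i+j)$ times, and the two groups cross each other $ij$ times. Hence the inner product equals
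$$\langle w,w'\rangle\sum_{i,j\ge0}q^{r(i+j)+ij}\big\langle\Sigma(\mathsf R_iv\otimes\mathsf L_jv'),\ \mathsf R_jx\otimes\mathsf L_ix'\big\rangle,$$
where $\Sigma$ flips the two middle legs. The term $i=j=0$ is the tensor product inner product. So
$$\|J^*J-1\|\le C^2\big((1-|q|^r)^{-2}-1\big),$$
which tends to $0$ as $r\to\infty$. ∎

## 3. Superrigidity of $N$

This section uses only $q$ and the graded space $H$. Each $H[d]$ is infinite-dimensional.

**Lemma 3.1.**

(a) On any $\mathcal F(H\oplus L)$, the operators $\Phi$ and $P_n$ lie in $C^*(\lambda(N),\rho(N))$, and every $N$-central vector is a multiple of $\Omega$. In particular $N$ is a II$_1$ factor.

(b) Each $\Gamma[d]$ contains a unitary.

(c) A unitary $u\in\Gamma$ with $u\,s(H[0])\,u^*\subset s(H_{\mathbb C})$ is scalar.

*Proof.* (a) Apply Lemma 2.1 with $f_i=f_i'\in H[0]$. This puts $\Phi$ in the C\*-algebra and shows that central vectors are fixed by $\Phi$. Since $q\neq0$, the numbers $q^n$ are distinct isolated points of the spectrum, so functional calculus gives $P_n$.

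(b) Take a maximal partial isometry $u\in\Gamma[d]$. If it is not unitary, then $(1-uu^*)\Gamma[d](1-u^*u)\ne0$, because $N$ is a finite factor. The polar part of a nonzero element of this space enlarges $u$, a contradiction.

(c) Take $f_i\in H[0]$ orthonormal and write $us(f_i)u^*=s(f_i')$. The $f_i'$ are orthonormal, and $\langle u,s(f_i')^*us(f_i)\rangle=1$. Averaging gives $|\langle u,\Phi u\rangle|\ge1$, so $u$ is scalar. ∎

### The bimodules $\mathcal H_m$

For $m\geq1$, let $\mathcal H_m$ be the $\Gamma$-bimodule with cyclic vector $\xi$ satisfying
$$\langle\xi,a\xi b\rangle=\tau(\Phi^m(a)b).$$
It has the antiunitary involution $(a\xi b)^*=b^*\xi a^*$. Giving $\xi$ degree $0$ defines a grading $\mathcal H_m=\bigoplus_d\mathcal H_m[d]$.

We use a concrete model. Let $w_1,\dots,w_k$ be words of length $m$ whose $mk$ letters are orthonormal real vectors in $L$. By (2.1), the map
$$a_0\xi a_1\otimes\xi a_2\otimes\dots\otimes\xi a_k\longmapsto a_0W(w_1)a_1\cdots W(w_k)a_k\tag{3.1}$$
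embeds $\mathcal H_m^{\otimes_\Gamma k}$ into $\mathcal F(H\oplus L)$.

Call a subspace $E=\bigoplus_{j\le n}\mathcal F_j(H')$, with $H'\subset H$ finite-dimensional, a *box*. For a word $w$ in $L$, (F3) and induction on length give
$$\operatorname{span}\,W(E)\,w\,W(E)=E\otimes w\otimes E.\tag{3.2}$$

We also have a canonical identification
$$\mathcal H_m[d]^{\otimes_Nk}=\big(\mathcal H_m^{\otimes_\Gamma k}\big)[kd].\tag{3.3}$$
The natural map is isometric because $\Gamma$-valued inner products of bounded vectors of equal degree lie in $N$. It is onto because homogeneous unitaries move degree across the tensor signs.

**Lemma 3.2.**

(a) The $\Gamma$-bimodule $\mathcal F(H\oplus L)\ominus\mathcal F(H)$ is a direct sum of copies of the $\mathcal H_m$, $m\ge1$.

(b) For fixed $m$, the $N$-bimodules $\mathcal H_m[d]$ are irreducible and pairwise inequivalent.

(c) Put $\mathcal K=\mathcal H_1[0]=\overline{N\xi N}$. Then $\xi^{\otimes k}$ is an eigenvector of every bounded $N$-bimodular operator on $\mathcal K^{\otimes_Nk}$.

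*Proof.* (a) By Lemma 3.1(a), a nonzero closed sub-bimodule is invariant under all $P_n$. Choose in it a unit vector $\zeta$ of least length $m$. Then $m\geq1$, $\Phi\zeta=q^m\zeta$, and $\ell(h)^*\zeta=r(h)^*\zeta=0$ for $h\in H_{\mathbb C}$.

Moving annihilation operators to the right with (F2), we see that these conditions determine $\langle\zeta,a\zeta b\rangle$ for all polynomials $a,b\in\Gamma$. The word $w_1$ satisfies the same conditions, so $\zeta$ generates a copy of $\mathcal H_m$. Zorn's lemma finishes the proof.

(b) By (3.2), $P_m$ restricts on $\mathcal H_m$ to the rank one projection onto the cyclic vector $\xi$. So $\lambda(\Gamma)$ and $\rho(\Gamma)$ generate $B(\mathcal H_m)$. Averaging over $\hat D$, the operators $\lambda(a)\rho(b)$ with $a\in\Gamma[d]$, $b\in\Gamma[-d]$, $d\in D$, span a weakly dense subspace of $\bigoplus_dB(\mathcal H_m[d])$.

For such $a,b$, take $f_i\in H[d]$ orthonormal. Then $as(f_i)^*$ and $s(f_i)b$ lie in $N$. Lemma 2.1 gives $\lambda(a)\rho(b)\Phi\in C^*(\lambda(N),\rho(N))$, so this algebra contains every $\lambda(a)\rho(b)P_n$. Therefore $\lambda(N)$ and $\rho(N)$ generate the von Neumann algebra $\bigoplus_dB(\mathcal H_m[d])$.

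(c) In the model given by (3.1) and (3.3), $P_k$ restricts to the rank one projection onto $\xi^{\otimes k}$. It commutes with bimodular operators by Lemma 3.1(a). ∎

### The superrigidity theorem

**Theorem 3.3.** Let $p\in N_2$ be a projection and $\theta:N_1\to pN_2p$ an isomorphism. Then $p=1$ and $q_1=q_2$. Moreover, there is a homogeneous unitary $u\in\Gamma_2$ such that
$$\theta\Phi_1\theta^{-1}=\operatorname{Ad}u\circ\Phi_2\circ\operatorname{Ad}u^*\quad\text{on }N_2.$$

*Proof.* Drop the index $2$ and identify $N_1=pNp$. Write $\tau$ for the trace of $\Gamma$ and $\tau_1=\tau(p)^{-1}\tau$ for that of $N_1$.

**Step 1.** *There are $m\ge1$, $d\in D$ and $\eta=\eta^*\in p\mathcal H_m[d]p$ with*
$$\langle\eta,a\eta b\rangle=\tau(\Phi_1(a)b),\qquad a,b\in N_1.\tag{3.4}$$

Put $\tilde N=\Gamma_q(H\oplus H)[0]$ and $\mathcal L=p(L^2\tilde N\ominus L^2N)p$. Let $\mathfrak C=C^*(\lambda(N_1),\rho(N_1))\subset B(L^2N_1)$. By Lemma 3.1(a), $\mathfrak C$ contains the projections $\mathsf p_0,\mathsf p_1$ onto lengths $0$ and $1$ for $N_1$.

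Choose degree preserving isometries $H\oplus H\to H$ that converge strongly to the identity on the first summand. They embed $\tilde N$ into the ultrapower $N^\omega$, fixing $N$. Hence $\mathcal L\subset L^2(N_1^\omega)$, and the bimodule structure of $\mathcal L$ extends to a representation $\sigma$ of $\mathfrak C$.

The range of $\sigma(\mathsf p_0)$ consists of $pNp$-central vectors. A nonzero such vector $\zeta$ would give a nonzero $N$-central vector $\sum_iv_i\zeta v_i^*\perp\Omega$, where the $v_i\in Np$ are partial isometries with $v_1=p$ and $\sum_i v_iv_i^*=1$. This contradicts Lemma 3.1(a). So $\sigma(\mathsf p_0)=0$, and $\sigma$ annihilates the compact operators.

We claim that $\sigma(\mathsf p_1)\ne0$. Let $x_n=s(f_n)\in N_1$, with $f_n\in H_1[0]$ orthonormal. This sequence is bounded in operator norm, weakly null, and fixed by $\mathsf p_1$. Choose positive, finite rank, degree preserving operators $T_j$ on $H$ with $\|T_j\|<1$ and $T_j\to1$ strongly. Let $\beta_j:N\to\tilde N$ be induced by the isometry
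$$h\mapsto\big(T_jh,(1-T_j^2)^{1/2}h\big).$$
Then $\beta_j\to\mathrm{id}$ pointwise, and $E_N\beta_j=\Gamma_q(T_j)$ is compact on $L^2N$. Choose $n_j$ so that $y_j=\beta_j(x_{n_j})$ satisfies $\|E_Ny_j\|_2\to0$.

The vectors $\zeta_j=p(y_j-E_Ny_j)p\in\mathcal L$ satisfy $\|\zeta_j-y_j\|_2\to0$. Since the $y_j$ are bounded in operator norm,
$$\|\sigma(S)\zeta_j-\beta_j(Sx_{n_j})\|_2\to0$$
for $S=\lambda(a)\rho(b)$. By linearity and norm approximation, this holds for all $S\in\mathfrak C$. Taking $S=\mathsf p_1$ proves the claim.

For polynomials $a,b\in N_1$, the operator
$$\mathsf p_1\lambda(a)\rho(b)\mathsf p_1-\tau_1(\Phi_1(a)b)\,\mathsf p_1$$
has finite rank. Indeed, by (2.1) its compression to a subspace of finite codimension vanishes. (Minimality of $\mathsf p_1$ modulo the compacts is also used in [DY].) So a vector $\eta\in\sigma(\mathsf p_1)\mathcal L$ with $\|\eta\|^2=\tau(p)$ satisfies (3.4), first for polynomials and then for all $a,b$ by normality.

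This vector generates a copy of the irreducible bimodule $\mathcal K_1$ that Lemma 3.2 attaches to $N_1$. By Lemma 3.2(a,b) and factoriality of $N$, $\mathcal L$ lies in a direct sum of irreducible $pNp$-bimodules $p\mathcal H_m[d]p$. So $\mathcal K_1$ is isomorphic to one of them, and we may take $\eta\in p\mathcal H_m[d]p$.

Since $\Phi_1$ is symmetric, $\eta^*\in p\mathcal H_m[-d]p$ also satisfies (3.4). By Lemma 3.2(b), $d=-d$ and $\eta^*\in\mathbb T\eta$. After multiplying $\eta$ by a phase, $\eta^*=\eta$.

**Step 2.** *For all $k$, the vector $\eta_k=\eta^{\otimes k}\in\mathcal H_m^{\otimes_\Gamma k}$ lies in $\overline{\Gamma\xi^{\otimes k}\Gamma}$.*

Since $\eta$ is homogeneous, (3.4) gives $\langle\eta,a\eta\rangle=\langle\eta,\eta a\rangle=\tau(pa)$ for all $a\in\Gamma$. Thus $\eta$ is a bounded vector, and
$$\|\zeta\otimes\eta\|=\|\zeta p\|,\qquad\|\eta\otimes\zeta\|=\|p\zeta\|\tag{3.5}$$
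for $\zeta$ in any $\Gamma$-bimodule. In particular $\|\eta_k\|=\|\eta\|$.

Define $T(a)=\langle\eta,a\xi\rangle_\Gamma\in\Gamma$, so that $\langle b,Ta\rangle=\langle\eta b,a\xi\rangle$. Then $T$ extends to a contraction on $L^2\Gamma$. It is self-adjoint because $\eta=\eta^*$ and $\xi=\xi^*$. By induction,
$$\langle\eta_k,a\xi^{\otimes k}b\rangle=\tau(T^k(a)b).\tag{3.6}$$
As $\xi$ is cyclic, $T\ne0$. By self-adjointness, $T^k\ne0$. So the projection $\Pi_k$ onto $\overline{\Gamma\xi^{\otimes k}\Gamma}$ does not annihilate $\eta_k$.

The projection $\Pi_k$ is $\Gamma$-bimodular and preserves degree. By (3.3) and factoriality of $N$, it restricts to an $N_1$-bimodular projection on
$$p\big(\mathcal H_m^{\otimes_\Gamma k}\big)[kd]\,p=(p\mathcal H_m[d]p)^{\otimes_{N_1}k}\cong\mathcal K_1^{\otimes_{N_1}k}.$$
By Lemma 3.2(c) for $N_1$, $\eta_k$ is an eigenvector of $\Pi_k$. Hence $\Pi_k\eta_k=\eta_k$.

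**Step 3.** *$T$ has eigenvalue $1$ or $-1$.*

Fix $r\ge r_0$ and put $\varepsilon=\|\eta\|/16$. By Step 2 there are a box $E$ and a finite sum $\eta'=\sum_ia_i\xi^{\otimes r}b_i$, with $a_i,b_i\in W(E)$, such that $\|\eta_r-\eta'\|\le\varepsilon$. We show that this one box serves for all $k>r$.

Work in the model (3.1). Put $w=w_1\otimes\dots\otimes w_r$ and $w'=w_{r+1}\otimes\dots\otimes w_k$, and let $L'$ be the span of the letters of $w'$. By Step 2, (3.2) and Lemma 2.2, $\eta_k$ is obtained from a unique $\zeta\in\mathcal F(H)\otimes\mathcal F(H)$ by inserting $w\otimes w'$ between the two legs.

By (3.5), $\eta_k$ is within $\varepsilon$ of $\eta'\otimes\eta_{k-r}$. By (F3), the latter vector lies in $E\otimes w\otimes\mathcal F(H\oplus L')$. Apply Lemma 2.2 with middle block $w$ and outer space $H\oplus L'$. The map $v\mapsto w'\otimes v$ is isometric on $\mathcal F(H)$, so
$$\|((1-P_E)\otimes1)\zeta\|\le2\varepsilon.$$
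The same argument with $\eta_{k-r}\otimes\eta'$ gives $\|(1\otimes(1-P_E))\zeta\|\le2\varepsilon$. Hence $\zeta$ is within $4\varepsilon$ of $E\otimes E$. By Lemma 2.2 and (3.2),
$$\operatorname{dist}\big(\eta_k,\ \operatorname{span}W(E)\xi^{\otimes k}W(E)\big)\le8\varepsilon=\|\eta\|/2 .$$

Let $\mathcal B$ be an orthonormal basis of $W(E)$. The Gram matrix of $(a\xi^{\otimes k}b)_{a,b\in\mathcal B}$ tends to the identity, since $\Phi^{mk}\to\tau$. With (3.6) we obtain
$$\liminf_k\sum_{a,b\in\mathcal B}|\tau(T^k(a)b)|^2>0.$$
But $T^{2k}$ converges strongly to the projection onto $\ker(1-T^2)$. This kernel is therefore nonzero.

**Step 4.** *Conclusion.*

Let $u\in L^2\Gamma$ be a unit vector with $Tu=\pm u$. Then $\langle\eta u,u\xi\rangle=\pm1$, while $\|u\xi\|=1$ and $\|\eta u\|=\|pu\|_2\le1$. So $pu=u$ and $u\xi=\pm\eta u$. For $x\in\Gamma$ it follows that
$$\tau(u^*u\,\Phi^m(x))=\langle u\xi,u\xi x\rangle=\langle\eta u,\eta ux\rangle=\tau(u^*ux).$$
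Iterating gives $\tau(u^*ux)=\tau(x)$. Hence $u$ is a unitary in $\Gamma$, $p=1$, and $\eta=\pm u\xi u^*$.

For $\gamma\in\hat D$, the unitary $v=u^*\gamma(u)$ satisfies $v\xi v^*\in\mathbb T\xi$. So $|\langle v,\Phi^mv\rangle|=1$, and $v$ is scalar. Thus $u$ is homogeneous and normalizes $N$.

Now (3.4) reads $\Phi_1=\operatorname{Ad}u\circ\Phi^m\circ\operatorname{Ad}u^*$ on $N$. Comparing eigenvalues gives $q_1=q^m$. Since $p=1$, the same argument applies to $\theta^{-1}$ and gives $q=q_1^{m'}$ with $m'\geq1$. So $m=1$. ∎

**Corollary 3.4.** If $p_1N_1p_1\cong p_2N_2p_2$ for nonzero projections $p_i\in N_i$, then $\tau(p_1)=\tau(p_2)$, $q_1=q_2$ and $|D_1|=|D_2|$.

*Proof.* After amplification, one $N_i$ is isomorphic to a corner of the other. Theorem 3.3 gives the first two equalities, and $N_1\cong N_2$.

Let $\mathcal S(N)=\{\alpha\Phi\alpha^{-1}:\alpha\in\operatorname{Aut}N\}$. By Theorem 3.3, it consists of the maps $\operatorname{Ad}u\circ\Phi\circ\operatorname{Ad}u^*$ with $u$ a homogeneous unitary, and any isomorphism carries $\mathcal S(N_1)$ onto $\mathcal S(N_2)$. By Lemma 3.1(c), such a map determines $u$ up to a scalar. By Lemma 3.1(b), the degree of $u$ then identifies $\mathcal S(N)/\operatorname{Inn}N$ with $D$. ∎

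**Proof of Theorem D.** Take $D=0$. The first assertion is Corollary 3.4. By Theorem 3.3, any automorphism commutes with $\Phi$ after an inner perturbation. It then preserves the self-adjoint part $s(H)$ of the $q$-eigenspace, so it equals $\Gamma_q(U)$ for some $U\in O(H)$. Uniqueness of $U$ follows from Lemma 3.1(c). ∎

## 4. Locating the base algebra

We use Popa's criterion [Po1, Theorem 2.1 and Corollary 2.3]. For von Neumann subalgebras $Q,A$ of a II$_1$ factor $M$, the following are equivalent, and define $Q\prec A$.

- There are a finite set $S\subset M$ and $\delta>0$ with $\sum_{x,y\in S}\|E_A(xay)\|_2^2\ge\delta$ for all $a\in\mathcal U(Q)$.
- There are projections $p\in Q$ and $p'\in A$, a normal unital $*$-homomorphism $\psi:pQp\to p'Ap'$, and a nonzero partial isometry $v\in p'Mp$ with $va=\psi(a)v$ for all $a\in pQp$.

Let $(k_i)$ be the standard basis of $K$.

**Lemma 4.1.** $M$ is a II$_1$ factor, $A'\cap M=A\bar\otimes N$, and the normalizer of $A$ generates $M$. The normalizing unitaries induce exactly the full group of the orbit equivalence relation.

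*Proof.* By Lemma 3.1(b) there are unitaries $v_g\in\Gamma[\chi(g)]u_g$. They implement the action on $A$, and the spaces $(A\bar\otimes N)v_g$ span a dense subspace of $M$. Freeness gives the relative commutant, and ergodicity then gives factoriality. If $\sum_g b_gu_g$ is a normalizing unitary inducing the transformation $\phi$, then $\phi^{-1}=g^{-1}$ on the support of $b_g$. These supports cover $X$. ∎

The next lemma is essentially [JLU, Lemma 4.8]. We include a proof.

**Lemma 4.2.** For the data attached to [JLU] in Section 1, $M$ is generated by $A$ and the elements $S(g,k)=s(\delta_g\otimes k)u_g$. That is, $M=A\rtimes\Gamma_q^\pi(G,K)$.

*Proof.* Let $M_0\subset M$ be the algebra they generate. If $\pi_h\delta_{g'}=\delta_g$, Lemma 2.1 gives the bounded $\|\cdot\|_2$-limit
$$\frac1n\sum_{i\le n}S(g,k_i)^*S(h,k)S(g',k_i)\to q\,u_g^*s(\delta_h\otimes k)u_{hg'}.$$
For trivial $\pi$ the limit is $q\,s(\delta_h\otimes k)u_{g^{-1}hg}$. For conjugation it is $q\,s(\delta_{g^{-1}hg}\otimes k)u_h$. In both cases, $s(\delta_h\otimes k)u_{h'}\in M_0$ whenever $h$ and $h'$ are conjugate.

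Averaging $S(h,k_i)^*s(\delta_h\otimes k_i)u_{h'}$ gives $u_{h^{-1}h'}\in M_0$. Thus $u_c\in M_0$ for all $c\in[G,G]$. Products of the $S(g,k)$ and $u_c$ now yield every element $xu_g$ where $x$ is a monomial of degree $\chi(g)$ in the $s(\delta_h\otimes k)$. Together with $A$, these generate $M$. ∎

The rigidity assumption of [JLU] will be replaced by a spectral gap, following Popa's strategy in [Po2]. Say that an abelian subalgebra $Q\subset M$ is **gapped** if there are a finite set $F\subset Q'\cap M$ and $\kappa>0$ with
$$\|y-E_Qy\|_2\le\kappa\max_{z\in F}\|[y,z]\|_2\qquad(y\in M).\tag{4.1}$$

**Lemma 4.3.** If the datum is separating, then $A$ is gapped.

*Proof.* Let $h\in(H_\circ)_{\mathbb C}$ be a unit vector. By Lemma 2.1, the map
$$y\mapsto\frac1n\sum_{i\le n}s(h\otimes k_i)^*\,y\,s(h\otimes k_i)$$
acts on each summand $(L^2A\otimes\mathcal F(H))u_g$ within $4C/\sqrt n$ of $\langle h,\pi_gh\rangle(1\otimes\Phi)$.

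Compose these maps for $h=h_1,\bar h_1,\dots,h_l,\bar h_l$. The result has the form $\Psi_n(y)=|F_n|^{-1}\sum_{z\in F_n}z^*yz$ for a finite family $F_n$ in $N$. We have $\Psi_n(1)\to1$ in norm, and $\Psi_n\to\bigoplus_g\varphi(g)(1\otimes\Phi^{2l})$ in the norm of $B(L^2M)$.

Components of length zero occur in $M$ only for $g\in\ker\chi$. So the limit has norm at most $\max(c,q^2)<1$ on $L^2M\ominus L^2A$. Now fix a large $n$ and apply the identity
$$x=\Psi_n(x)+(1-\Psi_n(1))x-|F_n|^{-1}\sum_{z\in F_n}z^*[x,z]$$
to $x=y-E_Ay$. This gives (4.1). ∎

The construction $M=M(K)$ is functorial for isometries of $K$. Put $\hat M=M(K\oplus K)\supset M$. Let $K_n=\operatorname{span}(k_1,\dots,k_n)$, and let $\beta_n:M\to\hat M$ be induced by the isometry
$$V_nk=\big(P_{K_n}k,\,(1-P_{K_n})k\big).$$
Then $\beta_n\to\mathrm{id}$ pointwise in $\|\cdot\|_2$.

Put $B=A\rtimes G$. We identify the $L^2$-space of each ambient crossed product with $L^2B\otimes\mathcal F$, through $xW(v)\leftrightarrow x\otimes v$.

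**Proposition 4.4.** If $Q\subset M$ is abelian and gapped, then $\beta_n\to\mathrm{id}$ uniformly in $\|\cdot\|_2$ on the unit ball of $Q$.

*Proof.* Put $R=Q'\cap M$ and $\tilde M=M(K\oplus K\oplus K)$. Isometries $K^{\oplus3}\to K$ that fix $K_n\oplus0\oplus0$ induce an embedding $\tilde M\subset M^\omega$ fixing $M$. Inequality (4.1) passes to $Q^\omega\subset M^\omega$, so $R'\cap M^\omega=Q^\omega$. In particular $R'\cap\tilde M$ is abelian.

We claim that $R'\cap\hat M\subset M$. It suffices to show that a self-adjoint $x\in R'\cap\hat M$ with $E_Mx=0$ vanishes. Let $x'\in\tilde M$ be its image under the exchange of the second and third copies of $K$. Then $xx'=x'x$.

Say that a letter has *type $i$* if it comes from the $i$-th copy of $K$. Consider words in letters of types 1, 2, 3 in which both types 2 and 3 occur. Let $\mathcal Y$ be the closed span of those in which every letter of type 2 precedes every letter of type 3. Define $\mathcal Y'$ with the opposite order.

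Both spaces are graded by length, and in each length they are orthogonal for the undeformed inner product. By (F1), $\mathcal Y\cap\mathcal Y'=0$.

Approximate first $x$ and then $x'$ in $L^2$ by finite sums of elements $bW(v)$, with $b\in B$. By (F3), $xx'\in L^2B\otimes\mathcal Y$. Likewise $x'x\in L^2B\otimes\mathcal Y'$. So $xx'=0$, and
$$0=\tau(x^2x'^2)=\|E_M(x^2)\|_2^2 .$$
Thus $x=0$, proving the claim.

For $y\in\hat M$, the element $E_{Q^\omega}(y)$ lies in the closed convex hull of $\{uyu^*:u\in\mathcal U(R)\}$. It therefore lies in $R'\cap\hat M\subset M$. Hence
$$\|y-E_My\|_2\le\kappa\max_{z\in F}\|[y,z]\|_2 .$$
Take $y=\beta_n(a)$, with $a$ in the unit ball of $Q$. Since $E_M\beta_n$ is the conditional expectation onto $M(K_n)$,
$$\|\beta_n(a)-a\|_2=\sqrt2\,\|y-E_My\|_2\le2\sqrt2\,\kappa\max_{z\in F}\|z-\beta_n(z)\|_2 .$$
The right side tends to $0$ and does not depend on $a$. ∎

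**Proposition 4.5.** Suppose the datum is separating. Let $Q\subset M$ be a subalgebra whose normalizer generates $M$. If $\beta_n\to\mathrm{id}$ uniformly on the unit ball of $Q$, then $Q\prec A$.

*Proof.* **Choice of a test word.** Choose $t$ with $c^t\le1/4$ and $r:=2lt\ge r_0$. Then choose $n$ such that $\beta=\beta_n$ satisfies
$$\varepsilon:=\sup_{a\in\mathcal U(Q)}\|\beta(a)-a\|_2\le\tfrac1{16}(2C^{1/2})^{-r}.$$
Put $H'=H_\circ\otimes V_nK$ and $L=H_\circ\otimes(K_n^\perp\oplus0)$. These are orthogonal $G$-invariant spaces.

Let $h_1',\dots,h_r'$ be the list $h_1,\bar h_1,\dots,h_l,\bar h_l$ repeated $t$ times. Put
$$w=\bigotimes_{i=1}^r(h_i'\otimes k_{n+i})\in\mathcal F_r(L),\qquad z=W(w)=\prod_{i=1}^rs(h_i'\otimes k_{n+i})\in N.$$
Then $\langle w,\pi_gw\rangle=\varphi(g)^t$ and $\|z\|\le(2C^{1/2})^r$.

Let $y\in\hat M$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{\beta(a)a^*:a\in\mathcal U(Q)\}$. Then $\|y\|\le1$, $\|y-1\|_2\le\varepsilon$, and $ya=\beta(a)y$ for $a\in Q$. In particular
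$$\|yza-z\beta(a)\|_2\le2\varepsilon\|z\|\le1/8\qquad(a\in\mathcal U(Q)).\tag{4.2}$$

**Use of the normalizer.** Choose increasing $\hat D$-invariant boxes $E_j\subset\mathcal F(H')$ and increasing finite-dimensional subspaces $E_j'\subset\mathcal F_r(L)$, each with dense union. Let $\Pi_j$ be the orthogonal projection onto
$$L^2B\otimes J\big(\mathcal F(H')\otimes E_j'\otimes E_j\big),$$
which is closed by Lemma 2.2. This subspace is invariant under left multiplication by $B$ and by $s(H')$, since boxes are stable under deleting letters. So $\Pi_j$ and $\Pi=\sup_j\Pi_j$ commute with left multiplication by $\beta(M)$.

For every $x\in M$ we have
$$\sup_{a\in\mathcal U(Q)}\|(\Pi-\Pi_j)(yxa)\|_2\to0 .\tag{4.3}$$
If $x$ is a normalizing unitary, this follows from $yxa=\beta(xax^*)yx$. The general case follows by linearity and $\|\cdot\|_2$-density.

Write $\beta(a)=\sum_gu_gb_g$, where $b_g\in L^2A\otimes\mathcal F(H')$ has degree $\chi(g)$. Then
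$$z\beta(a)=\sum_gu_gW(\pi_g^{-1}w)b_g,$$
and $W(\pi_g^{-1}w)$ simply prefixes the word $\pi_g^{-1}w$. So $z\beta(a)$ lies in the range of $\Pi$.

By (4.2) and (4.3) there is $j$ with $\|(1-\Pi_j)z\beta(a)\|_2\le1/4$ for all $a\in\mathcal U(Q)$. By Lemma 2.2, the unit vector $(1\otimes J)^{-1}z\beta(a)$ is within $1/2$ of $L^2B\otimes\mathcal F(H')\otimes E_j'\otimes E_j$. That is,
$$\sum_g\|P_{E_j'}\pi_g^{-1}w\|^2\,\|(1\otimes P_{E_j})b_g\|^2\ge3/4.\tag{4.4}$$

**Reduction to finitely many group elements.** Let $S$ be the set of $g$ such that $\chi(g)$ is one of the finitely many degrees occurring in $E_j$ and $\|P_{E_j'}\pi_g^{-1}w\|^2\ge1/2$.

Suppose $S$ is infinite. Choose distinct $g_i\in S$ with the same value of $\chi$, such that $\pi_{g_i}^{-1}w$ converges weakly to some $w_\infty$. Since $E_j'$ is finite-dimensional,
$$1/2\le\|w_\infty\|^2=\lim_i\lim_{i'}\varphi(g_ig_{i'}^{-1})^t\le1/4,$$
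which is absurd. So $S$ is finite.

The terms with $g\notin S$ contribute at most $1/2$ to (4.4). Hence $\sum_{g\in S}\|(1\otimes P_{E_j})b_g\|^2\ge1/4$.

Let $(v_i)$ be a homogeneous orthonormal basis of $E_j$. For $g\in S$ and $\deg v_i=\chi(g)$, write $u_gW(v_i)=\beta(x_{g,i})$ with $x_{g,i}\in M$. The last inequality becomes
$$\sum_{g,i}\|E_A(x_{g,i}^*a)\|_2^2\ge1/4\qquad(a\in\mathcal U(Q)).$$
By Popa's criterion, $Q\prec A$. ∎

## 5. Proofs of the classification theorems

**Proof of Theorem A.** Identify $M=M_1=M_2$. If both data are separating, then Lemmas 4.1 and 4.3 and Propositions 4.4 and 4.5 give $A_1\prec A_2$ and $A_2\prec A_1$. From now on we assume only these two relations.

*A partial isomorphism.* This step is in the spirit of [MV, Theorem 3.3]. The left action of $A_2$ and the right action of $A_1$ on $L^2M$ define a spectral measure $\mathsf E$ on $X_2\times X_1$.

An intertwiner $v$ for $A_1\prec A_2$ is supported on the graph of a partial Borel map $X_2\to X_1$. Multiplying $v$ on the left by $(A_2\bar\otimes N_2)v_g$ and on the right by $(A_1\bar\otimes N_1)v_h$, with $g\in G_2$ and $h\in G_1$, only translates this graph. Since $M$ is a factor, the resulting vectors span a dense subspace of $L^2M$. So $\mathsf E$ is concentrated on countably many graphs of partial maps $X_2\to X_1$.

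By symmetry, $\mathsf E$ is also concentrated on countably many graphs of partial maps $X_1\to X_2$. Intersecting, we find a nonzero vector supported on the graph of a partial Borel bijection. The marginals of its spectral measure are absolutely continuous. Restrict to the sets where their densities are positive, and take the polar part of the vector.

We obtain projections $p_i\in A_i$, an *isomorphism* $\psi:A_1p_1\to A_2p_2$, and a nonzero partial isometry $v\in p_2Mp_1$ with $va=\psi(a)v$.

*Unitary conjugacy.* Put $e_1=v^*v$ and $e_2=vv^*$. Then $e_i$ lies in the type II$_1$ algebra $A_i\bar\otimes N_i$, whose center-valued trace is $E_{A_i}$. After cutting down $v$, $p_1$ and $p_2$, we may assume that $E_{A_1}(e_1)=p_1/n$ for an integer $n$. Then $e_2$ has central support $p_2$.

The map $\operatorname{Ad}v$ sends $A_1e_1$ onto $A_2e_2$. Passing to relative commutants, it gives an isomorphism
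$$e_1(A_1\bar\otimes N_1)e_1\to e_2(A_2\bar\otimes N_2)e_2 .$$
Disintegrate this isomorphism over the centers and apply Corollary 3.4 in almost every fiber. We get assertion 1, and also $E_{A_2}(e_2)=p_2/n$.

Choose partial isometries $w_{i,1},\dots,w_{i,n}\in A_i\bar\otimes N_i$ with initial projection $e_i$ and final projections summing to $p_i$. Replace $v$ by $\sum_jw_{2,j}vw_{1,j}^*$. Now $v^*v=p_1$, $vv^*=p_2$ and $vA_1v^*=A_2p_2$.

Cut down again so that $\tau(p_1)=\tau(p_2)=1/n'$ for an integer $n'$. By ergodicity there are $n'$ partial isometries normalizing $A_i$, with initial projection $p_i$ and final projections in $A_i$ summing to $1$. The same formula now gives a unitary conjugating $A_1$ onto $A_2$. This proves assertion 2.

Assertion 3 follows from the description of the normalizer in Lemma 4.1. ∎

**Proof of Corollary B.** By Lemma 4.2, the algebras have the form $M_i$. In case 1, let $\{g_1,\dots,g_l\}$ be the given finite set and take $h_j=\delta_{g_j}$. Then $\varphi$ is the indicator function of its centralizer, so the datum is separating. In case 2, the base algebras intertwine into each other by [JLU, Corollary 6.3]. In both cases Theorem A applies. ∎

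**Proof of Theorem C.** Let $\theta:M_1\to M_2$ be an isomorphism. By Theorem A, $q_1=q_2=:q$, and we may assume $\theta(A_1)=A_2$. Let $\Delta$ be the induced orbit equivalence and $\omega$ its cocycle. For $g\in G_1$ put
$$\tilde u_g=\sum_{h\in G_2}u_h1_{\Delta\{x\,:\,\omega(g,x)=h\}}\in M_2 .$$

On $A_1'\cap M_1=A_1\bar\otimes\Gamma_1$, the map $\theta$ disintegrates as $\theta(y)(\Delta x)=\theta_x(y(x))$. By Theorem D, $\theta_x$ equals $\Gamma_q(U_x)$ up to an inner automorphism, for a unique $U_x$. The assignment $\theta_x\mapsto U_x$ is a map between Polish spaces with analytic graph, hence Borel. So $x\mapsto U_x$ is measurable.

The unitary $\theta(u_g)\tilde u_g^*$ commutes with $A_2$, so it lies in $A_2\bar\otimes\Gamma_2$. Therefore, for almost every $x$, the maps
$$\theta_{gx}\circ\Gamma_q(\pi_1(g)\otimes1)\qquad\text{and}\qquad\Gamma_q(\pi_2(\omega(g,x))\otimes1)\circ\theta_x$$
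differ by an inner automorphism. Uniqueness in Theorem D gives the required identity.

Conversely, given $\Delta$ and $(U_x)$, put $\theta(y)(\Delta x)=\Gamma_q(U_x)(y(x))$ and $\theta(u_g)=\tilde u_g$. These formulas respect the crossed product relations and the trace, and their images generate $M_2$. So they define an isomorphism.

Finally, the left regular representation is separating, with $h_1=\delta_e$. Define $\iota_x:\ell^2_{\mathbb R}G\to\ell^2_{\mathbb R}(Gx)$ by $\iota_x\delta_g=\delta_{g^{-1}x}$. Then $\iota_{gx}\pi_g=\iota_x$. For any orbit equivalence $\Delta$, let $\Delta_*$ be the induced map between the $\ell^2$-spaces of the orbits. The field $U_x=(\iota_{\Delta x}^{-1}\Delta_*\iota_x)\otimes1$ satisfies the required identity. ∎
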